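\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calO}{\mathscr O}
\newcommand{\calG}{\mathscr G}
\newcommand{\calH}{\mathscr H}
\newcommand{\calP}{\mathscr P}
\newcommand{\calT}{\mathscr T}
\newcommand{\calD}{\mathscr D}
\newcommand{\calB}{\mathscr B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bfd}{\mathbf d}
\newcommand{\bfe}{\mathbf e}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
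\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\RBR}{R_{\mathrm{Br}}}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\DeclareMathOperator*{\E}{\mathbb E}

\title[Failures of the Hasse principle in a family of del Pezzo surfaces]{On the number of failures of the Hasse principle in a family of del Pezzo surfaces of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the counterexamples to the Hasse principle in the Birch--Swinnerton-Dyer family of del Pezzo surfaces of degree four studied by Jahnel and Schindler. Neither Schinzel's hypothesis nor the finiteness of Tate--Shafarevich groups is assumed. Our asymptotic formula holds for every discriminant $D$, saves a power of the height bound $N$, and is uniform for $|D|\leq N^{1-\eps}$. We also show that the Brauer--Manin obstruction accounts for every counterexample in the family, including those with Brauer group of order four.
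\end{abstract}

\maketitle

\section{Introduction}

This paper determines how many members of a family of del Pezzo surfaces of degree four have points everywhere locally, but no rational point. For a squarefree integer $D\neq1$ and $A,B\in\Z$, consider the surface $S^{(D;A,B)}\subset\bbP^4$ with equations
\begin{equation}\label{family}
\begin{split}
t_0t_1&=t_2^2-Dt_3^2,\\
(t_0+At_1)(t_0+Bt_1)&=t_2^2-Dt_4^2.
\end{split}
\end{equation}
Put
$$n=A-B,\qquad G=(n-1)^2-4B,\qquad \Delta=2ABnG.$$
The surface is smooth exactly when $\Delta\neq0$. We write $R_D(N)$ for the number of pairs with $|A|,|B|\leq N$ and $\Delta\ne0$ for which the Hasse principle fails, and $\RBR(N)$ for the number of those where the failure is due to a Brauer--Manin obstruction.

For fixed $D>1$ with $D\equiv1\pmod 8$, Jahnel and Schindler \cite[Theorem 1.1]{JS} found an asymptotic expansion of $\RBR(N)$. Its leading term has order $N^2/(\log N)^{1/4}$, and its ineffective error term saves any power of $\log N$. They obtained the same expansion for $R_D(N)$ conditionally on Schinzel's hypothesis and the finiteness of Tate--Shafarevich groups \cite[Theorem 1.2]{JS}. Our main theorem removes both hypotheses and the restrictions on $D$. It also saves a power of $N$ and allows $D$ to grow with $N$.

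Let $\calH$ be the contour that leaves $9/10$ along the lower side of the real axis, goes round $1$ counterclockwise on a small circle, and returns along the upper side.

\begin{theo}\label{main}
Let $D\neq\pm1$ be a squarefree integer.

a) One has $R_D(N)=\RBR(N)$ for every $N$.

b) There is an absolute constant $\delta>0$ such that, for $N\geq|D|$,
$$R_D(N)=\frac1{2\pi i}\int_{\calH}Z_D(s)N^{s+1}\,ds+O_\eps\bigl(N^{2+\eps}(|D|/N)^{\delta}\bigr).$$
Here $Z_D$ is the combination of Euler products given in \eqref{defZ}. The implied constant is effective and independent of $D$.

c) There are real constants $C_k(D)$ such that, for every integer $J\geq0$,
$$R_D(N)=\frac{N^2}{(\log N)^{1/4}}\Biggl(\sum_{k=0}^{J}\frac{C_k(D)}{(\log N)^{k/2}}+O_{D,J}\Bigl(\frac1{(\log N)^{(J+1)/2}}\Bigr)\Biggr).$$
The constant $C_0(D)$ is given by \eqref{defC} and is positive. Uniformly for $|D|\leq N^{1-\eps}$,
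$$R_D(N)=C_0(D)\frac{N^2}{(\log N)^{1/4}}\Bigl(1+O_\eps\Bigl(\frac{\log\log N}{(\log N)^{1/2}}\Bigr)\Bigr).$$
\end{theo}

The value $D=-1$ has to be excluded, since then $(1:0:0:0:1)$ lies on every member of the family. Part a) is a consequence of the following result on individual surfaces.

\begin{theo}\label{hasse}
Let $D\neq 1$ be squarefree and let $L_1,\dots,L_4\in\Q[t_0,t_1]$ be linear forms such that
\begin{equation}\label{bsd}
S:\quad L_1L_2=t_2^2-Dt_3^2,\qquad L_3L_4=t_2^2-Dt_4^2
\end{equation}
is a smooth surface. Then $S(\Q)$ is dense in the Brauer--Manin set of $S$.
\end{theo}

This is the conjecture of Colliot-Th\'el\`ene and Sansuc for all surfaces of Birch--Swinnerton-Dyer type over $\Q$.

\begin{rem}
We use three recent theorems as stated in the following preprints: the $2$-converse theorem for elliptic curves \cite{OA1}, the zero-free half-plane for Dirichlet $L$-functions \cite{OA2}, and Kai's estimate for Gowers norms of primes in number fields \cite{Ka}. They are recalled as Theorems \ref{converse}, \ref{zerofree} and \ref{kai}.
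\end{rem}

V\'arilly-Alvarado and Viray \cite{VV} treated general surfaces of the form \eqref{bsd}, under the two hypotheses above. Recently, Colliot-Th\'el\`ene and Skorobogatov \cite{CS} combined \cite{OA1} with the theorem of Green, Tao and Ziegler. They obtained the first unconditional results of this kind for quartic del Pezzo surfaces of Picard rank one. They require a pencil of genus one curves whose singular fibres all lie over rational points, and which satisfies Condition~(D) of \cite{CSS}.

The pencil $(t_0:t_1)$ on \eqref{family} has singular fibres over $\Q(\sqrt G)$. This is a real quadratic field for almost all $(A,B)$, whereas the theorem of Achenjang and Woo \cite{AW} on prime values of linear forms and a quadratic form concerns imaginary fields. Moreover, Condition~(D) fails when $\Br S/\Br\Q$ has order four. Obstructions on such surfaces were found by Lyczak and Sarapin \cite{LS}. Brauer--Manin obstructions have been counted in other families by de la Bret\`eche and Browning \cite{BB} and by Mitankin and Salgado \cite{MS}.

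To prove Theorem \ref{hasse}, we follow Swinnerton-Dyer's method \cite{CSS}, but allow the quadratic factor of the discriminant to have two variable prime divisors. The resulting bilinear structure also lets us impose a non-abelian condition on the prime values of the linear factors. When Condition~(D) fails, this gives control of the Cassels--Tate pairing. The use of that pairing within the method goes back to Harpaz \cite{Ha}.

Section \ref{local} contains the local information about the Brauer class of the family. In section \ref{asymp}, we count the surfaces obstructed by this class. Section \ref{primes} supplies the primes for the first and second descent, which occupy sections \ref{descent} and \ref{second}. Theorem \ref{main} is proved in the last section. Throughout, $K=\Q(\sqrt D)$, its quadratic character is $\chi$, and $\Nm$ denotes a norm. Implied constants in sections \ref{local}, \ref{asymp} and \ref{final} do not depend on $D$.

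\section{Local solubility and evaluation of the Brauer class}\label{local}

Let $\alpha=(D,(t_0+At_1)/t_1)$ be the Brauer class of \cite[\S3]{JS}. We write its local values as signs. The value at a $\Q_v$-point is the Hilbert symbol $(t_i(t_0+Ct_1),D)_v$, for any $i\in\{0,1\}$ and $C\in\{A,B\}$ for which the first entry is non-zero.

For $A,B\in\Q_v$ with $\Delta\ne0$, put $\sigma_v(A,B)=\pm1$ if the surface has $\Q_v$-points and $\alpha$ has the constant value $\pm1$ on them. Put $\sigma_v(A,B)=0$ otherwise. For integers $A,B$, the surface is everywhere locally soluble and obstructed by $\alpha$ if and only if $\prod_v\sigma_v=-1$. The indicator function of this event is
\begin{equation}\label{indicator}
\frac12\Bigl(\prod_v\sigma_v^2-\prod_v\sigma_v\Bigr).
\end{equation}

On the chart $t_1=1$, we write $x=t_0$. The difference of the two equations is
\begin{equation}\label{diff}
x^2+(A+B-1)x+AB=D(t_3^2-t_4^2).
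\end{equation}
If $p\mid D$ and $A,B\in\Z_p$, then every $\Q_p$-point lies in this chart and has integral coordinates there. Indeed, for an integral solution, $p\mid t_1$ implies in turn that $p$ divides $t_2$, $t_0$, $t_3$ and $t_4$.

\begin{lem}\label{easy}
a) If $D$ is a square in $\Q_v$, then $\sigma_v=1$. If $D<0$, then $\sigma_\infty=0$ for $A,B<0$, and $\sigma_\infty=1$ otherwise.

b) Let $p$ be odd and inert in $K$, and let $A,B\in\Z_p$ not both be divisible by $p$. Then $\sigma_p=1$ if $p\nmid n$, and $\sigma_p=\frac12\bigl(1+\leg Bp\bigr)$ if $p\mid n$.
\end{lem}

\begin{proof}
In the split case, $(0:0:\sqrt D:1:1)$ is a point. For $D<0$, the real point $(1:0:0:0:|D|^{-1/2})$ has value $1$. As $x\geq0$ on real points, the value $-1$ requires $A,B<0$. It is then attained at $x=0$. Part b) is contained in \cite[Lemmas 3.1 and 3.2]{JS}, which use only that $p$ is odd and inert.
\end{proof}

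\begin{lem}\label{ramified}
Let $p\mid D$ be odd and $j\in\{1,2\}$. The function $\phi=\sigma_p^j1_{p\nmid\Delta}$ on $\Z_p^2$ depends only on $(A,B)$ modulo $p$. With $\kappa_1=0$ and $\kappa_2=5/16$, one has
$$\frac1p\sum_{B\bmod p}\phi(B+n,B)e^{2\pi ihB/p}=\begin{cases}O(p^{-1/2})&\text{if }p\nmid h,\\ \kappa_j+O(p^{-1/2})&\text{if }p\mid h,\ p\nmid n(n^2-1).\end{cases}$$
\end{lem}

\begin{proof}
Let $p\nmid\Delta$. At a $\Q_p$-point, $x$ reduces to a root of the left hand side of \eqref{diff} that is a non-zero square. The value of $\alpha$ is $\leg{x+B}p$. Conversely, such a root is simple and gives a point with $t_3=t_4=0$.

In terms of $y=x+B$, the roots are the solutions of $B=yy'$ with $y'=1-n-y$, and $x=y(y+n)$. Put $a(y)=\leg yp+\leg{y+n}p$. Then
$$\phi(B+n,B)=\frac12\sum_{y\in\F_p:\ yy'=B}\operatorname{sgn}\bigl(a(y)+a(y')\bigr)^j.$$
If $p\nmid n$, this holds for all but three values of $B$, and if $p\mid n$, then $\phi=0$. The summand is a fixed multilinear polynomial in the Legendre symbols of $y$, $y+n$, $1-n-y$ and $1-y$. Its constant term is $2\kappa_j$. These four linear polynomials have distinct roots when $p\nmid n(n^2-1)$. For $p\nmid h$, the phase $hyy'$ is quadratic. Both estimates now follow from Weil's bound.
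\end{proof}

\begin{lem}\label{constant}
There is an absolute integer $c_0\geq2$ with the following property. If $A,B\in\Z_p$ and $1\le k=\nu_p(\Delta)<\infty$, then $\sigma_p$ is constant on the class of $(A,B)$ modulo $p^{c_0k}$.
\end{lem}

\begin{proof}
We may suppose that $p$ does not split. The surface is smooth over every field in which $D\Delta\ne0$. By the Nullstellensatz, there is an $e$ such that all $(D\Delta t_i)^e$ lie in the ideal of $\Z[D,A,B,t_0,\dots,t_4]$ generated by the two equations and the $2\times2$ minors of their Jacobian. So at a primitive $\Z_p$-point, some minor has valuation at most $2ek$. For large $c_0$, Hensel's lemma gives a point on any congruent surface that agrees with the given one modulo $p^{(c_0-2e)k}$.

The form $y^2-Dz^2$ has valuation at most $2$ at primitive vectors. Hence $t_0,t_1$ are not both divisible by $p^2$. It follows that one of $t_0+At_1$ and $t_0+Bt_1$ has valuation at most $k+1$. Thus one of the products $t_i(t_0+Ct_1)$ has valuation at most $k+2$, and its square class is the same at both points. By symmetry, $\alpha$ has the same set of values on both surfaces.
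\end{proof}

\section{First asymptotics}\label{asymp}

For $j\in\{1,2\}$, $e\in\{0,1\}$ and $\Re s>1$, let $Z_{j,e}(s)=\prod_vZ_{v,j,e}(s)$, where
\begin{align*}
Z_{\infty,j,e}(s)&=\int_{[-1,1]^2}\sigma_\infty\,(n,D)_\infty^e\,|n|^{s-1}\,dA\,dB,\\
Z_{p,j,e}(s)&=\frac p{p-1}\int_{\Z_p^2}\sigma_p^j\,(n,D)_p^e\,|n|_p^{s-1}\,dA\,dB.
\end{align*}
Put
\begin{equation}\label{defZ}
Z_D=\tfrac12(Z_{2,0}+Z_{2,1}-Z_{1,0}-Z_{1,1}).
\end{equation}
The continuation of these functions to $\calH$ will come out of the proof below.

\begin{theo}[\cite{OA2}]\label{zerofree}
No Dirichlet $L$-function has a zero with $\Re s>7/8$.
\end{theo}

By Littlewood's classical argument, $L(s,\psi)\ll_\eps(N|s|)^\eps$ for characters $\psi$ of conductor $N^{O(1)}$, whenever $\Re s\geq9/10$ and $|s-1|\geq1/\log N$.

\begin{prop}\label{count}
There is an absolute $\delta\in(0,1/2)$ such that, for $j\in\{1,2\}$ and $|D|\leq N$,
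$$\sum_{\substack{|A|,|B|\leq N\\ \Delta\neq0}}\prod_v\sigma_v^j=\frac1{2\pi i}\int_\calH(Z_{j,0}+Z_{j,1})(s)N^{s+1}ds+O_\eps\bigl(N^{2+\eps}(|D|/N)^\delta\bigr).$$
\end{prop}

\begin{proof}
{\em First step: decomposition.} Put $\phi_{2,0}=0$. For odd $p\mid D$, let $\phi_{p,0}$ be the function of Lemma \ref{ramified}. For $p\nmid2D$, put $\phi_{p,0}=\frac12(1+\leg Bp)$ if $p$ is inert and divides $n$, and $\phi_{p,0}=1$ otherwise. For $k,r\geq1$, set
$$\phi_{p,k}=(\sigma_p^j-\phi_{p,0})1_{\nu_p(\Delta)=k},\qquad \phi_r=\prod_p\phi_{p,\nu_p(r)}.$$
Then $\sum_r\phi_r$ equals $\prod_p\sigma_p^j$ if $\Delta\neq0$, and every $\phi_r$ vanishes if $\Delta=0$. By Lemma \ref{easy}, $\phi_r\neq0$ implies that $r\mid\Delta$ and that every prime factor of $r$ divides $2Dd$, where $d=\gcd(A,B)$.

We claim that, for $1\leq R\leq N$,
\begin{equation}\label{tail}
\sum_{|A|,|B|\leq N}\sum_{r>R}|\phi_r|\ll N^{2+\eps}R^{-1/8}.
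\end{equation}
The inner sum is $O(N^\eps)$, and there are $O(N^2R^{-1/8})$ pairs with $d>R^{1/8}$. Fix $d\leq R^{1/8}$. If the inner sum is non-zero, then one of $A,B,n,G$ has a divisor $r'\gg R^{1/4}$ composed of primes dividing $2Dd$. There are $O(N^\eps)$ possible $r'\ll N^2$. Each occurs for $O(N(N/r'+1))$ pairs, since $G=(n-1)^2-4B$. Summing over $d$ gives \eqref{tail}.

{\em Second step: the sum over $B$.} Fix $r\leq R$ and put $T=r^{c_0}$. For $n\neq0$, the real $B$ with $|B|,|B+n|\leq N$ and $\sigma_\infty=1$ form an interval, up to finitely many points. Call its length $b_\infty(n)$, and put
$$b_p(n)=\int_{\Z_p}\phi_{p,\nu_p(r)}(B+n,B)\,dB.$$
By Lemma \ref{constant}, the factors of $\phi_r$ with $p\mid r$ are constant on classes of $B$ modulo $T$. The other non-constant factors belong to primes $p\mid Dn$. Each has period $p$, and its Fourier coefficients at non-zero frequencies are $O(p^{-1/2})$, by Lemma \ref{ramified} or by the size of the Gauss sum. If $m$ is the product of these primes, the product of the factors has Fourier coefficients $\ll m^\eps(\gcd(h,m)/m)^{1/2}$. Completing the sum in each class modulo $T$, we get
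$$\sum_{|A|,|B|\leq N}\sigma_\infty\phi_r=\sum_{n\neq0}\prod_vb_v(n)+O(T|D|^{1/2}N^{3/2+\eps}).$$

{\em Third step: the sum over $n$.} We identify primitive Dirichlet characters with id\`ele class characters $\psi=\prod_v\psi_v$ of finite order. Define $Z^{(r)}(s,\psi)$ like $Z_{j,e}(s)$, with $\phi_{p,\nu_p(r)}$ in place of $\sigma_p^j$ and $\psi_v(n)$ in place of $(n,D)_v^e$. Mellin inversion and orthogonality of characters give
$$\sum_{n\ne0}\prod_vb_v(n)=\sum_\psi\frac1{2\pi i}\int_{\Re s=2}Z^{(r)}(s,\psi)N^{s+1}\,ds.$$
Only characters whose conductor divides $\operatorname{lcm}(T,D)$ contribute.

We estimate the factors for $9/10\leq\Re s\leq2$. The real factor vanishes for odd $\psi$. For even $\psi$, it is $(2^{s+2}-2\cdot1_{D<0})/(s(s+1))$. At $p\nmid2Dr$, the factor is
$$\frac1{1-\psi(p)p^{-s}}\quad\text{if $p$ splits},\qquad\frac{1-\frac12\psi(p)p^{-s}}{1-\psi(p)p^{-s}}\quad\text{if $p$ is inert}.$$
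The product of these is $L(s,\psi)^{3/4}L(s,\psi\chi)^{1/4}$ times a holomorphic function of size $O(N^\eps)$. Each factor at $p\mid 2r$ is $O(1)$. At an odd $p\mid D$ with $p\nmid r$, the factor is the mean of $b_p\psi_p$ over $\F_p^*$. By Lemma \ref{ramified}, $b_p-\kappa_j$ has mean square $O(1/p)$. Parseval's identity and the Cauchy--Schwarz inequality show that the absolute values of these means, summed over all characters of $\F_p^*$, total $O(1)$.

Hence the product of the factors at $p\mid2Dr$, summed in absolute value over $\psi$, is $O(TN^\eps)$. Using Theorem \ref{zerofree}, we move the contour to $\Re s=9/10$. A singularity at $s=1$ occurs only for $\psi=1$ and $\psi=\chi$. Therefore
\begin{multline}\label{fixedr}
\sum_{|A|,|B|\leq N}\sigma_\infty\phi_r=\frac1{2\pi i}\int_\calH\bigl(Z^{(r)}(s,1)+Z^{(r)}(s,\chi)\bigr)N^{s+1}ds\\+O\bigl(r^{c_0}N^{2+\eps}(|D|/N)^{1/10}\bigr).
\end{multline}

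{\em Fourth step: the sum over $r$.} The support of $\phi_{p,k}$, $k\geq1$, has volume $O(p^{-k/4})$. For $p\nmid2D$, the volume is also at most $p^{-2}$. By H\"older's inequality,
$$\int_{\Z_p^2}|\phi_{p,k}|\,|n|_p^{-1/10}\ll\begin{cases}p^{-k/5}&\text{if }p\mid2D,\\ p^{-\max(k,8)/5}&\text{if }p\nmid2D.\end{cases}$$
Multiply by $p^{k/20}$ and sum over $k$. This gives $O(1)$ in the first case and $O(p^{-6/5})$ in the second. If the circle in $\calH$ has radius $1/\log N$, it follows that
$$\sum_rr^{1/20}|Z^{(r)}(s,\chi^e)|\ll N^\eps\qquad(s\in\calH).$$
Also $\sum_rZ^{(r)}(s,\chi^e)=Z_{j,e}(s)$, which provides the continuation. We sum \eqref{fixedr} over $r\leq R$, complete the main term and use \eqref{tail}. The total error is
$$\ll N^{2+\eps}\bigl(R^{-1/20}+R^{c_0+1}(|D|/N)^{1/10}\bigr).$$
The choice $R=(N/|D|)^{1/(20c_0+20)}$ proves the proposition.
\end{proof}

\section{Prime values of linear forms on a quadratic field}\label{primes}

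Let $F$ be a real or imaginary quadratic field. We identify its ring of integers $\calO$ with $\Z^2$. Let $L_1,\dots,L_4$ be $\Q$-linear forms on $F$, and $\Sigma$ a finite set of places of $\Q$ containing $\infty,2,3,5$. For $p\notin\Sigma$, we assume that the $L_j$ are $p$-integral and that the binary sextic $L_1L_2L_3L_4\Nm$ is separable modulo $p$.

\begin{prop}\label{schinzel}
For $v\in\Sigma$, let $u_v\in(F\otimes\Q_v)^*$ satisfy $\prod_jL_j(u_v)\neq0$. Let $\rho_0\in\calO$ be a unit at the primes of $\Sigma$. There are $u\in F$ and a totally positive $\rho\in\calO$ with the following properties.

a) For finite $p\in\Sigma$, the pair $(u,\rho)$ is as close as we wish to $(u_p,\rho_0)$. A positive multiple of $u$ is as close as we wish to $u_\infty$.

b) The quotient $u/\rho$ is integral outside $\Sigma$. Up to $\Sigma$-units, the numbers $L_1(u),\dots,L_4(u)$, $\Nm(u/\rho)$ and $\Nm\rho$ are distinct primes $p_1,\dots,p_6\notin\Sigma$.

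c) Suppose that we are also given a sign $\epsilon$, and a quadratic Hecke character $\psi$ of $K$ that differs from its Galois conjugate. Put $\gamma(p)=\frac12\sum_{\Nm\fp=p}\psi(\fp)$. Then we can arrange that $\gamma(p_1)\gamma(p_2)\neq-\epsilon$.
\end{prop}

We start with some preparations. After scaling the $L_j$ by $\Sigma$-units, we have $L_j(u_\infty)>0$ and $L_j(u_p)\in\Z_p^*$ for finite $p\in\Sigma$. Let $\fa$ be the fractional ideal that is generated by $u_p$ at $p\in\Sigma$ and is trivial elsewhere. Let $M$ be a large power of the product of the primes in $\Sigma$. Let $\calB$ and $\calB'$ be small boxes around $1$ and $u_\infty$ in $F\otimes\R$.

For large $U$, consider the $\pi\in\fa\cap U\calB'$ for which $\pi\fa^{-1}$ is a prime ideal of degree one and $\pi\rho_0\equiv u_p$ modulo $M\fa$ at every $p\in\Sigma$. By the prime number theorem of Hecke and Mitsui (see \cite{Ka2}), there are $\gg U^2/\log U$ of them. We fix a set $\calP$ of at least $U$ such elements, with distinct norms. We shall take $u=\pi\rho$, where $\rho\in X\calB$, $\rho\equiv\rho_0\pmod M$ and $X\geq U^{10}$.

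For a finitely supported real function $f$ on $\Z^e$, we normalize the Gowers norms by
$$\|f\|_{s,Y}^{2^s}=Y^{-e(s+1)}\sum_{x,h_1,\dots,h_s\in\Z^e}\ \prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h).$$
For a number field $k$, put $\Lambda_k(x)=\log\Nm\fp$ if $(x)$ is a positive power of a prime $\fp$, and $\Lambda_k(x)=0$ otherwise. The Cram\'er model $\Lambda_k^\sharp$ of level $w$ is supported on the integers of $k$ that are coprime to all $p<w$. Its value there is $(\operatorname{res}_{s=1}\zeta_k)^{-1}\prod_{p<w}\prod_{\fp\mid p}(1-1/\Nm\fp)^{-1}$.

\begin{theo}[{\cite[Theorem 2.2]{Ka}; for $k=\Q$, \cite{Le}}]\label{kai}
Fix an integral basis of $k$, and let $\exp((\log Y)^{1/100})<w<\exp((\log Y)^{1/3})$. The restriction $f$ of $\Lambda_k-\Lambda_k^\sharp$ to $[-Y,Y]^{[k:\Q]}$ satisfies $\|f\|_{s,Y}\ll_{k,s,C}(\log Y)^{-C}$ for all $s\geq2$ and $C>0$.
\end{theo}

The bound persists if $f$ is restricted to a smaller box and a fixed residue class. To see this, expand the cutoff into additive characters, at the cost of a power of $\log Y$.

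Let $\Gamma\cong\Z$ be a subgroup of $\Q$ containing $\Z$ and all $L_j(\fa)$. Functions on $\Z$ are extended by zero to $\Gamma$, which does not change their norms.

\begin{lem}\label{bilinear}
Let $b:\calO\to[-1,1]$ be supported in $X\calB$, and let $f_1,\dots,f_4:\Gamma\to[-1,1]$ be supported on numbers of size $O(UX)$. Put
$$T(f_1,\dots,f_4)=\E_{\pi\in\calP}X^{-2}\sum_\rho b(\rho)\prod_{j=1}^4f_j(L_j(\pi\rho)).$$
There are absolute constants $c,C,s>0$ such that
$$T(f_1,\dots,f_4)\ll U^{-c}+U^C\min\bigl(\|f_1\|_{8,UX},\dots,\|f_4\|_{8,UX},\|b\|_{s,X}\bigr)^c.$$
\end{lem}

The first half of the proof is a bilinear estimate of the kind used in \cite{FH} and \cite{GS}. The second half replaces functions by dual functions, as in \cite{PP}.

\begin{proof}
{\em First step.} For the moment, we allow the $f_j$ to depend on $\pi$. Let $k_j$ generate the kernel of $L_j$ on $\fa$, and let $p=\Nm(\pi\fa^{-1})\asymp U^2$. For large $U$, the kernel of $\rho\mapsto L_j(\pi\rho)$ on $\calO$ is generated by $pk_j/\pi$, which has length $\asymp U$. So the fibres of this form in $X\calB$ have $O(X/U)$ points. For $\pi'\neq\pi$, the eight forms $L_j(\pi\rho)$ and $L_j(\pi'\rho)$ are pairwise non-proportional. Indeed, $\pi k_i/(\pi'k_j)$ has different valuations at the two primes above $p$, and so is irrational.

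By the Cauchy--Schwarz inequality,
$$T^2\ll U^{-1}+\E_{\pi\neq\pi'}\Bigl|X^{-2}\sum_{\rho\in X\calB}\prod_jf_{j,\pi}(L_j(\pi\rho))f_{j,\pi'}(L_j(\pi'\rho))\Bigr|.$$
Let $v_1,\dots,v_7$ generate the kernels of the seven forms other than $L_1(\pi\rho)$. Put $d_i=L_1(\pi v_i)$, so that $0<|d_i|\ll U^2$, and let $H=\lfloor X/U^2\rfloor$. Let $\mu$ be the distribution of $((h_i-h_i')d_i)_{i\leq7}$ for uniform $h,h'\in\{1,\dots,H\}^7$. Then $\mu\leq H^{-7}$. Define the dual function
$$\calD_{\pi,\pi'}f(x)=\sum_{y\in\Gamma^7}\mu(y)\prod_{\omega\in\{0,1\}^7\setminus\{0\}}f(x+\omega\cdot y).$$

Shifting $\rho$ by $\sum h_iv_i$ changes the normalized inner sum above by $O(1/U)$. Average over $h$ and apply the Cauchy--Schwarz inequality in each $h_i$. This removes every function except $f_{1,\pi}$. What remains is the sum over $\rho$ of a non-negative function of $L_1(\pi\rho)$. The bound on the fibres now gives
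\begin{equation}\label{vdc}
T^{256}\ll U^{-1}+\E_{\pi\neq\pi'}\frac1{UX}\sum_xf_{1,\pi}(x)\,\calD_{\pi,\pi'}f_{1,\pi}(x).
\end{equation}
If $f_1$ does not depend on $\pi$, one more application of Cauchy--Schwarz, in $y$, bounds the last term by $O(U^{21}\|f_1\|_{8,UX}^{128})$. By symmetry, this proves the estimate in terms of each $f_j$.

{\em Second step.} For a small constant $c'>0$, the function
$$f_{1,\pi}^*(x)=\frac{c'U}X\sum_{\rho:\ L_1(\pi\rho)=x}b(\rho)\prod_{j\geq2}f_{j,\pi}(L_j(\pi\rho))$$
is bounded by $1$. For every family $f=(f_\pi)$, we have
$$T(f,f_2,f_3,f_4)=\E_\pi\frac1{c'UX}\sum_xf_\pi(x)f^*_{1,\pi}(x).$$
Hence $T(f_1,\dots,f_4)^2\ll T(f_1^*,f_2,f_3,f_4)$. Apply \eqref{vdc} to the right hand side, and choose the best $\pi'$ for each $\pi$. We obtain
$$T(f_1,\dots,f_4)^{512}\ll U^{-1}+|T(\calD_1,f_2,f_3,f_4)|,$$
where each $\calD_{1,\pi}$ is a dual function and is bounded by $1$. Repeating this in the other three positions gives
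$$T(f_1,\dots,f_4)^{512^4}\ll U^{-1}+|T(\calD_1,\dots,\calD_4)|.$$

Now fix $\pi$ and expand the four dual functions. We work in a prime field $\F$ of order $\asymp UX$, large enough to avoid wrap-around. The contribution of $\pi$ is $U^{O(1)}$ times an average over $(\rho,y^{(1)},\dots,y^{(4)})\in\F^2\times\F^{28}$. The function averaged is the product of $b(\rho)$ and $509$ factors bounded by $1$. One factor is $\prod_jH^7\mu_j(y^{(j)})$. Each of the others is a function of some $L_j(\pi\rho)+\omega\cdot y^{(j)}$ with $\omega\neq0$.

Thus every one of these factors is invariant under translation by the graph of a linear map $\F^2\to\F^{28}$. We apply the Cauchy--Schwarz inequality along each graph. This bounds the average by the $U^{509}(\F^2)$-norm of $b$, which is $O(\|b\|_{509,X})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{schinzel}]
Let $U$ be a large fixed power of $\log X$, and $w=\exp((\log X)^{1/10})$. Extend $\gamma$ by zero away from the primes, or take $\gamma=0$ if c) is not wanted. The numbers $n_j=L_j(\pi\rho)$ are positive integers prime to $M$. It suffices to show that
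\begin{equation}\label{positive}
\E_{\pi\in\calP}\sum_{\substack{\rho\in X\calB\\ \rho\equiv\rho_0\,(M)}}\Lambda_F(\rho)\bigl(1+\epsilon\gamma(n_1)\gamma(n_2)\bigr)\prod_{j=1}^4\Lambda(n_j)\gg X^2.
\end{equation}
Indeed, higher prime powers, primes of degree two and coincidences among the $p_j$ contribute $O(X^{7/4})$.

Split \eqref{positive} into the sum without $\gamma$ and the sum with $\gamma$. All the functions involved are $O(\log X)$. By Lemma \ref{bilinear} and Theorem \ref{kai}, we may replace $\Lambda_F$, and every $\Lambda$ not accompanied by $\gamma$, by its Cram\'er model. The error is $o(X^2)$.

In the first sum, we now sift the values of $\Nm(\rho)n_1n_2n_3n_4$ by the primes $p<w$ outside $\Sigma$. For $p\neq\Nm(\pi\fa^{-1})$, this sextic in $\rho$ is separable modulo $p$. The density of the classes that survive is positive, as $p\geq7$, and equals
$$(1+O(p^{-2}))(1-1/p)^4\prod_{\fp\mid p}(1-1/\Nm\fp).$$
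At the remaining prime, the density is $1+O(1/p)$. The fundamental lemma of sieve theory shows that the first sum is $\gg X^2$.

For the second sum, we use
\begin{equation}\label{pnt}
\sum_{\substack{x\leq Y\\ x\equiv a\,(m)}}\gamma(x)\Lambda(x)\ll Ye^{-c\sqrt{\log Y}}\qquad(m\leq e^{\sqrt{\log Y}}).
\end{equation}
This is the prime ideal theorem for the twists $\psi\cdot(\xi\circ\Nm)$ by Dirichlet characters $\xi$ modulo $m$. Such a twist differs from its Galois conjugate, and hence is non-trivial. The two conjugates have the same $L$-function. Since at most one character to a given modulus has an exceptional zero, neither has one.

Replace the condition that $\Nm(\rho)n_3n_4$ has no prime factor below $w$ by an upper bound sieve of level $\exp((\log X)^{1/5})$. By the fundamental lemma, the error is $O(X^2(\log X)^{-C})$ for every $C$. For each modulus $d$ of the sieve, $(n_1,n_2)$ runs through a convex set and a union of residue classes to a modulus $O(dU^2)$. Summing over $n_1$ with \eqref{pnt}, we find that the second sum is $o(X^2)$.
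\end{proof}

\section{The first descent}\label{descent}

We shall produce rational points by means of the following result.

\begin{theo}[{\cite{OA1}, \cite[Corollary 1.3(i)]{CS}}]\label{converse}
Let $E/\Q$ be an elliptic curve with full rational $2$-torsion. If its $2^\infty$-Selmer corank is at most one, then its Tate--Shafarevich group is finite. In particular, if the kernel of the Cassels--Tate pairing on $\Sel_2(E)$ has dimension three, then every $2$-covering in this kernel has a rational point.
\end{theo}

Let $S$ be an everywhere locally soluble smooth surface \eqref{bsd}. Put
$$P=L_1L_2,\qquad Q=L_3L_4,\qquad L_5=g=Q-P.$$
By smoothness, $PQg$ is separable. We write $\sim$ for equality up to squares.

By a {\em cone}, we mean a quadric of rank four over $\Q$ containing $S$. The two equations \eqref{bsd} are cones of discriminant $D$, and their difference is a cone with the discriminant of $g$. If some cone has square discriminant, then $S$ is a conic bundle of degree four over $\bbP^1$. In that case, the Brauer--Manin obstruction to the Hasse principle is the only one \cite{CT}. We therefore assume that no cone has square discriminant.

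Then $g=\kappa\Nm(t_0-\theta t_1)$ for a quadratic field $F=\Q(\theta)$. For $j\leq4$, put $F_j=\Q$ and $u_j=L_j$, and let $k_j\in\Z^2$ be a primitive zero of $L_j$. Put $F_5=F$, $u_5=t_0-\theta t_1$ and $k_5=(\theta,1)$. We also assume that $Dg(k_3)$ is not a square. Otherwise, $S$ has a rational point with $L_3=t_2=t_4=0$.

\subsection*{The pencil}
For $t=(t_0,t_1)$ with $PQg\ne0$, let $E_t$ be the curve $Y^2=X(X-P)(X-Q)$. We write classes in $H^1(E_t[2])$ as triples $y=(y_1,y_2,y_3)$ of square classes with product $1$, so that the Kummer map is $(X,X-P,X-Q)$. The $2$-covering attached to $y$ is the intersection in $\bbP^3$ of
\begin{equation}\label{conics}
\begin{gathered}
H_1:\ y_2z_2^2-y_3z_3^2=gz_0^2,\qquad H_2:\ y_1z_1^2-y_3z_3^2=Qz_0^2,\\
H_3:\ y_1z_1^2-y_2z_2^2=Pz_0^2.
\end{gathered}
\end{equation}
The covering $C_t$ attached to $\bfd=(1,D,D)$ is a hyperplane section of $S$. The torsion points $(0,0)$ and $(P,0)$ have classes
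$$\bfe_1=(PQ,-P,-Q),\qquad\bfe_2=(P,-Pg,-g).$$

Let $W_v(t)$ be the image of the local Kummer map. It is locally constant in $t$, and isotropic for the pairing $(y_1,y_2')_v(y_2,y_1')_v$. Put $(i(j),\eta_j)=(3,-Q)$ for $j=1,2$, $(2,-P)$ for $j=3,4$, and $(1,P)$ for $j=5$. Let $a_p(y)\in\{0,1\}$ be $1$ if some entry of $y$ has odd valuation at $p$. If $p$ is odd, $\nu_p(L_j(t))=1$, and the other four $L_i(t)$ are units, then
\begin{equation}\label{node}
y\in W_p(t)\iff y_{i(j)}\,\eta_j(t)^{a_p(y)}\in\Q_p^{*2}.
\end{equation}
Indeed, the reduction has type $I_2$. The condition holds for points with non-singular reduction and for the $2$-torsion points, and both sides describe groups of order four.

Consider the triples of forms $m=(m_1,m_2,m_3)$, modulo squares, with
$$m_2=c_2L_1^{a_1}L_2^{a_2}g^{a_5},\qquad m_3=c_3L_3^{a_3}L_4^{a_4}g^{a_5},\qquad m_1\sim m_2m_3,$$
where $c_2,c_3\in\Q^*$ and $a_j\in\{0,1\}$. We call $m$ {\em even} if $a_1=a_2$ and $a_3=a_4$. For even $m$, written with squarefree entries, put
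$$\delta_j(m)=(m_{i(j)}\eta_j^{a_j})(k_j)\in F_j^*/F_j^{*2}.$$
These homomorphisms are trivial on $\bfe_1$ and $\bfe_2$. We have $\delta_j(\bfd)=D$ for $j\leq4$, and $\delta_5(\bfd)=1$. Let $\calG$ be the group of even $m$ with $\delta_j(m)\in\langle\delta_j(\bfd)\rangle$ for all $j$. It contains $\calG_0=\langle\bfe_1,\bfe_2,\bfd\rangle$, which has dimension three. Condition~(D) says that $\calG=\calG_0$.

\begin{lem}\label{group}
Either $\calG=\calG_0$, or $\calG=\langle\calG_0,\bfm\rangle$ and one of the following holds.

I) $F=K$ and $\bfm=(D,D,1)$.

II) There is an identity $Z^2=c_1P+c_3g$, with a rational linear form $Z$ and constants such that $c_1c_3(c_3-c_1)\sim c_1c_3g(k_3)\sim D$. In this case, $\bfm=(c_1,c_1c_3g,c_3g)$.
\end{lem}

\begin{proof}
Modulo $\bfe_1$ and $\bfe_2$, an element of $\calG$ has $a_1=\dots=a_4=0$. Put $c_1=c_2c_3$. If $a_5=0$, then $c_2,c_3\in\langle D\rangle$ and $c_1$ is a square in $F$. This gives only $\langle\bfd\rangle$, unless we are in case I.

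Let $a_5=1$. Then $c_1P(\theta,1)$ is a square in $F$. Hence $Z^2=c_1P+c'g$ for a rational linear form $Z$ and some $c'\in\Q$. As $P$ and $Q$ are non-degenerate, $c'\neq0,c_1$. Evaluation at $k_1$ gives $c'\sim g(k_1)$, whereas $c_3g(k_1)\in\langle D\rangle$. After multiplying by $\bfd$ if necessary, we may take $c_3=c'$. Evaluation at $k_3$ gives $g(k_3)\sim c_3-c_1$. Thus
$$\delta_3(m)=c_1c_3g(k_3)\sim c_1c_3(c_3-c_1).$$
This is the discriminant of the further cone
\begin{equation}\label{cone}
Z^2=c_1t_2^2-D(c_1-c_3)t_3^2-Dc_3t_4^2.
\end{equation}
It lies in $\langle D\rangle$ and is not a square, so we are in case II.

If both cases occurred, there would be four cones of discriminant $D$. The pencil would then be diagonalizable, with the product of its five discriminants a square. So the fifth cone would have square discriminant.
\end{proof}

Attach to case I the conic $\Nm\zeta=-\kappa$, $\zeta\in K$, and to case II the conic $c_3(c_1b_2^2-b_3^2)=1$. For every $t$, this conic is isomorphic to the conic $H_1$ of $\bfm(t)$. We call $S$ {\em special} if I or II holds and the conic has a rational point.

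For special $S$, we define $\omega\in K^*$. In case I, choose a linear form $\zeta_0$ over $K$ with $\zeta_0\bar\zeta_0=-g$, and put $\omega=\sqrt D\,\zeta_0(k_3)$. In case II, choose a rational point of the conic with $b_3(1+c_1b_2)\neq0$, and put
$$\omega=1+c_3b_2+b_3\sqrt{c_3(c_3-c_1)/c_1}.$$
Its norm is $c_3(1+c_1b_2)^2/c_1$. In both cases, $\Nm\omega\sim Dg(k_3)$ is not a square. So $K(\sqrt\omega)$ is not contained in any multiquadratic extension of $\Q$.

A special $S$ lies on a third cone of discriminant $D$. This is the difference of the equations in case I, and \eqref{cone} in case II. By the Hasse--Minkowski theorem, the cone has a smooth rational point. The tangent hyperplane $\ell=0$ at that point meets the cone in two planes that are conjugate over $K$. Hence the divisor of $\ell/L_1$ on $S$ is a norm from $K$, and
$$\beta=(D,\ell/L_1)\in\Br S.$$

\subsection*{Choice of a fibre}
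Assume that $S$ has an adelic point $(x_v)$ that is orthogonal to $\alpha=(D,L_3/L_1)$, and also to $\beta$ if $S$ is special.

{\em First step: local data.} Choose a finite set $\Sigma_0\supset\{\infty,2,3,5\}$ such that the ring of $\Sigma_0$-integers of $K$ is principal. Outside $\Sigma_0$, we require that $D$ and $\kappa$ are units, the $L_j$ are integral, $PQg$ has separable reduction, and $\alpha$ vanishes at all local points. If $S$ is special, we also require outside $\Sigma_0$ that $\beta$ vanishes at all local points, that $\zeta_0,Z,b_2$ are integral, and that $c_1,c_3,c_3-c_1,b_3,\omega$ are units, as far as these are defined. If I or II holds but $S$ is not special, we include a place at which the conic has no point.

After moving the $x_v$ slightly, they lie over vectors $t_v\in\Q_v^2$ with $PQg\neq0$. Since $P(t_v)$ and $Q(t_v)$ are local norms from $K$, orthogonality to $\alpha$ shows that the four products
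$$\prod_{v\in\Sigma_0}(D,L_j(t_v))_v\qquad(1\le j\leq4)$$
coincide. We make them equal to $1$, if necessary by multiplying one $t_v$ by a local non-norm.

We now add primes $q_1,q_2,q_3$ to $\Sigma_0$, and a fourth prime $q=q_4$ if $S$ is special. Each is chosen so that $-1$ and all primes already in the set are squares modulo it. For $q$, we also demand that $\leg\omega\fq=-1$ for a prime $\fq\mid q$ of $K$. This is possible by Chebotarev's theorem. Call the enlarged set $\Sigma$. By quadratic reciprocity, each $q_i$ is a square at all other places of $\Sigma$, and each $\Sigma$-unit prime to $q_i$ is a square modulo $q_i$.

Choose $t_{q_i}\in\Z_{q_i}^2$ such that, modulo the respective primes,
$$t_{q_1}\equiv r_1k_1,\qquad t_{q_2}\equiv r_2k_3,\qquad t_{q_3}\equiv k_3,\qquad t_{q}\equiv k_3,$$
where $r_1$ and $r_2$ are non-residues. We arrange that the form $L_1$ or $L_3$ that vanishes modulo $q_i$ has the value $q_i$.

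{\em Second step: the group $V$.} Let $V$ be the group of even $m$, with $\Sigma$-units $c_2,c_3$, such that
\begin{equation}\label{defV}
m(t_v)\in W_v(t_v)\quad(v\in\Sigma),\qquad\prod_{v\in\Sigma}\prod_{w\mid v}(\delta_j(m),u_j(t_v))_w=1\quad(1\le j\leq5).
\end{equation}
Here $w$ runs over places of $F_j$.

Evenness is already implied by the local conditions. Indeed, at $t_{q_1}$, the values of $g$ and $\eta_1$ are residues and those of $L_3$ and $L_4$ are non-residues. So \eqref{node} forces $a_3=a_4$. In the same way, $q_2$ forces $a_1=a_2$.

By construction, $\calG_0\subset V$. The class $(q_3,1,q_3)$ also lies in $V$. It is trivial at all other places of $\Sigma$, and at $t_{q_3}$ the values of $\eta_3,L_1,L_2$ and $\Nm u_5$ are residues. Likewise, $\bfq=(q,1,q)\in V$ if $S$ is special. We distinguish two cases and define a subgroup $V_*\subset V$ in each.
\begin{itemize}
\item[(1)] If $V\cap\calG=\calG_0$, put $V_*=\calG_0$.
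\item[(2)] Otherwise $\bfm\in V$, so that $S$ is special. Put $V_*=\langle\calG_0,\bfm,\bfq\rangle$.
\end{itemize}

{\em Third step: auxiliary primes.} A prime $\fp$ of $F_j$ of degree one, above $p\notin\Sigma$, defines a character $m\mapsto\leg{\delta_j(m)}\fp$ of $V$. Call $(j,\fp)$ {\em admissible} if the character is trivial on $\bfd$ and if, in case (2), $\leg qp=1$.

We claim that the common kernel of the admissible characters is $V_*$. By Chebotarev's theorem, it consists of the $m\in V$ for which every $\delta_j(m)$ lies in $\langle\delta_j(\bfd)\rangle$ in case (1), and in $\langle\delta_j(\bfd),q\rangle$ in case (2). This settles case (1). In case (2), the local condition at $q$ shows that $\nu_q(c_2)$ is even. After multiplication by $\bfq$ if necessary, so is $\nu_q(c_3)$. All $\delta_j(m)$ then have even valuation above $q$, whence $m\in\calG$.

Choose an integer $\rho_0$ of $F$ that is a unit at $\Sigma$. We take its norm to be a non-residue modulo $q_3$ and, in case (2), a residue modulo $q$. By reciprocity, all totally positive $\rho$ of prime norm that are close to $\rho_0$ at the finite places of $\Sigma$ define the same character of $V$, with $j=5$. It is admissible, and non-trivial on $(q_3,1,q_3)$.

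Extend this character to a basis of the dual of $V/V_*$, using admissible pairs $(j,\fp)$ with distinct residue characteristics $p$. For each of these pairs, choose $t_p\in\Z_p^2$ with $\fp\mid u_j(t_p)$ and $\nu_p(L_j(t_p))=1$, and with the other $L_i(t_p)$ units. We may suppose that $\rho_0$ is a unit at these primes as well.

Identify $\Q^2$ with $F$ by $u_5$, and apply Proposition \ref{schinzel} to $\Sigma$ together with these auxiliary primes. We obtain $t\in\Q^2$ and primes $p_1,\dots,p_6$. Let $\calT_j$ be the set of primes outside $\Sigma$ that divide $L_j(t)$. It consists of $p_j$, the auxiliary primes of index $j$ and, for $j=5$, the prime $p_6$. The $\calT_j$ are disjoint, and each of their primes divides $L_j(t)$ exactly once. Let $\calT$ be their union.

\begin{prop}\label{selmer}
If the approximation is close enough, then $m\mapsto m(t)$ is an isomorphism from $V_*$ onto $\Sel_2(E_t)$.
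\end{prop}

\begin{proof}
The map is injective, since no $\calT_j$ is empty. For $p\in\calT_j$ and even $m$ with $\Sigma$-units $c_2,c_3$, put $\tau_p(m)=\leg{\delta_j(m)}\fp$, where $\fp$ is the prime above $p$ that divides $u_j(t)$. As $t$ is proportional to $k_j$ modulo $\fp$, \eqref{node} says that $m(t)\in W_p(t)$ if and only if $\tau_p(m)=1$. By reciprocity in $F_j$, the second condition in \eqref{defV} is equivalent to
\begin{equation}\label{relation}
\prod_{p\in\calT_j}\tau_p(m)=1.
\end{equation}
The $\tau_p$ with $p\in\calT\setminus\{p_1,\dots,p_5\}$ are the basis chosen above. Hence all $\tau_p$ are trivial on $V_*$, and $V_*$ maps into the Selmer group. Furthermore, the five relations \eqref{relation} generate all relations among the $\tau_p$ on $V$.

Now let $y\in\Sel_2(E_t)$ and $m\in V$. The local pairing of $y$ with $m(t)$ is trivial outside $\calT$, since both classes lie in $W_v(t)$ there. At $p\in\calT$, it equals $\tau_p(m)^{a_p(y)}$, by \eqref{node}. The product formula gives $\prod_{p\in\calT}\tau_p^{a_p(y)}=1$ on $V$. Therefore $a_p(y)$ is constant on each $\calT_j$.

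It follows that $y=m'(t)$ for a triple $m'$ whose constants are $\Sigma$-units. This triple is even, by the conditions at $q_1$ and $q_2$. All $\tau_p(m')$ equal $1$. So $m'\in V$, and then $m'\in V_*$.
\end{proof}

In case (1), the Selmer group has dimension three. The Cassels--Tate pairing is alternating and has $\bfe_1,\bfe_2$ in its kernel, so it is trivial. By Theorem \ref{converse}, $C_t$ has a rational point, and so does $S$. We record what this gives for the family \eqref{family}.

\begin{prop}\label{generic}
Suppose that $\Delta\neq0$ and that none of $G$, $DG$ and $AB$ is a square. If $S^{(D;A,B)}$ has an adelic point orthogonal to $\alpha$, then it has a rational point.
\end{prop}

\begin{proof}
The form $Q+\lambda P$ has discriminant $(A+B+\lambda)^2-4AB$. This does not vanish for rational $\lambda$, and equals $G$ for $\lambda=-1$. So there are only three cones, of discriminants $D$, $D$ and $G$, and neither I nor II holds.
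\end{proof}

\section{The second descent}\label{second}

It remains to treat case (2). We identify $V_*$ with $\Sel_2(E_t)$, and write the Cassels--Tate pairing $\langle\ ,\ \rangle$ with values $\pm1$. All forms are evaluated at $t$.

\begin{lem}\label{pair1}
One has $\langle\bfd,\bfm\rangle=1$.
\end{lem}

\begin{proof}
The curve $C_t$ has an adelic point that is close to $(x_v)$ at $\Sigma_0$, and hence is orthogonal to $\beta$. By Manin's description of the Cassels--Tate pairing \cite[Theorem 6.2.3]{Sk}, it suffices to show that $\beta$ and $\bfm\bfd\bfe_2$ have the same image in $H^1(\Q,\Pic\overline{C_t})$.

On $C_t$, the divisor of $\ell/L_1$ is the norm of $\mathfrak d-\mathfrak d_\infty$, where $\mathfrak d$ and $\mathfrak d_\infty$ are effective divisors of degree two over $K$. They are cut out by lines on $H_2+\lambda H_3$ and on $H_3$, respectively. Here $\lambda=-1$ in case I, and $\lambda=(c_1-c_3)/c_3$ in case II. The image of $\beta$ is represented by the cocycle that sends the generator of $\operatorname{Gal}(K/\Q)$ to $R=[\mathfrak d-\mathfrak d_\infty]\in E_t(K)$.

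The point $R$ is anti-invariant, and so is a rational point of the twist of $E_t$ by $D$. Adding the coboundary of a half of $R$ turns our cocycle into the Kummer cocycle of $R$ on this twist. The corresponding triple has first entry $DX(R)$ and third entry $D(X(R)-Q)$.

The secant lines of a divisor class of degree two sweep out a quadric $H_2+\lambda H_3$. This defines a double cover $\Pic^2C_t\to\bbP^1$, branched at the singular quadrics $\lambda=\infty,0,-1,-Q/P$. With $\mathfrak d_\infty$ as origin, $\lambda$ becomes an affine function of $X$ that maps $\{0,P,Q\}$ onto $\{0,-1,-Q/P\}$. Since $E_t$ has a prime of multiplicative reduction, $j(E_t)\neq0,1728$, and there is only one such function. Hence $X=-\lambda P$.

In case I, the two entries are $DP$ and $-Dg$. In case II, we have $X(R)=(c_3-c_1)P/c_3$ and $X(R)-Q=-Z^2/c_3$, so the entries are $c_1P$ and $-Dc_3$. In both cases, the triple is $\bfm\bfd\bfe_2$.
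\end{proof}

Both $q$ and $P(t)$ are integral outside $\Sigma_0$ and are norms from $K$ everywhere locally. By Hasse's norm theorem, and since the $\Sigma_0$-integers of $K$ form a principal ideal domain, there are $\Sigma_0$-integers $\varpi$ and $\xi_0$ with
$$\Nm\varpi=q,\qquad\fq\mid\varpi,\qquad\Nm\xi_0=P(t).$$
We fix $\varpi$ independently of $t$. Let $\psi$ be the character of $K(\sqrt\varpi)/K$. It differs from its conjugate, because $q$ is not a square in $K$. Define $\gamma$ as in Proposition \ref{schinzel}. If $p$ splits in $K$ and $\leg qp=1$, then $\gamma(p)=\leg\varpi\fp$ for both $\fp\mid p$.

\begin{lem}\label{pair2}
One has $\langle\bfm,\bfq\rangle=-1$ and $\langle\bfd,\bfq\rangle=\epsilon\gamma(p_1)\gamma(p_2)$. The sign $\epsilon$ depends only on the data fixed before Proposition \ref{schinzel} was applied.
\end{lem}

\begin{proof}
Let $y\in\{\bfm,\bfd\}$, and let $\ell_i$ be a tangent form at a rational point of the conic $H_i$ of $y$. Cassels' formula \cite{Ca}, \cite{FSS} reads
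$$\langle y,\bfq\rangle=\prod_v\bigl(\ell_1\ell_3(z_v),q\bigr)_v,$$
for any local points $z_v$ of the covering \eqref{conics} at which $\ell_1\ell_3\neq0$. Put $\xi=z_1+z_2\sqrt D$ and $\zeta=z_3+z_2\sqrt D$. We use the following tangents.
$$\begin{array}{l|l|l}
y&\ell_1&\ell_3\\ \hline
\bfd&z_2-z_3&\Tr(\xi\bar\xi_0)+2Pz_0\\
\bfm,\text{ case I}&\Tr(\zeta\bar\zeta_0)-2gz_0&z_1-z_2\\
\bfm,\text{ case II}&c_3(c_1b_2z_2-b_3z_3)-z_0&Zz_1-c_3gz_2-Pz_0
\end{array}$$

{\em First step: only $v=q$ contributes.} The prime $q$ is a square at the other places of $\Sigma$, at the auxiliary primes and at $p_6$. It is a square at $p_1,\dots,p_5$ as well, since
$$\prod_{p\in\calT_j}\leg qp=(q,L_j(t))_q=1.$$
At $p\notin\Sigma\cup\calT$, the equations \eqref{conics} define a smooth curve over $\Z_p$, and $\ell_1,\ell_3$ are primitive. So the divisor of $\ell_1/\ell_3$ on this model has no vertical component, and is twice a divisor. Hence $\ell_1\ell_3$ has even valuation at local points.

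{\em Second step: the place $q$.} Embed $K$ into $\Q_q$ by $\fq$, and take $z_0=1$. Modulo $q$, we have $Q\equiv0$ and $P\equiv-g$. The numbers $P$ and $g$, and all rational $\Sigma_0$-units, are squares in $\Q_q$.

For $y=\bfd$, choose an integral point with $z_1\equiv\sqrt Dz_3\not\equiv0$ and $\xi\not\equiv-\xi_0$. Such a point exists, since only three non-zero classes of $z_2+z_3$ are excluded. Then $\xi\equiv\sqrt D(z_2+z_3)$, and
$$\ell_3=(\xi+\xi_0)(\bar\xi+\bar\xi_0)=\frac{P(\xi+\xi_0)^2}{\xi\xi_0}.$$
As $z_2^2-z_3^2=g/D$, we get $\ell_1\ell_3\sim\sqrt D\,\xi_0$.

For $y=\bfm$ in case I, take a point with $z_3\equiv\sqrt Dz_1\not\equiv0$ and $\zeta\not\equiv-\zeta_0$. The same computation, now with $z_1^2-z_2^2=P/D$, gives $\ell_1\ell_3\sim\sqrt D\,\zeta_0(t)\equiv\omega$.

In case II, take $(z_2,z_3)=(-b_2,-b_3)$. Then $\ell_1=-2$, and $z_1$ is a solution of $c_1z_1^2=Q+c_3gb_3^2$. Since $Z^2\equiv(c_3-c_1)g$, we can choose its sign so that $Zz_1\equiv gb_3\sqrt{c_3(c_3-c_1)/c_1}$. Thus $\ell_3\equiv g\omega$. In both cases, $\langle\bfm,\bfq\rangle=\leg\omega\fq=-1$.

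{\em Third step: reciprocity.} It remains to compute $\leg{\xi_0}\fq$. The primes outside $\Sigma_0$ that divide $P(t)$ are $q_1$ and those in $\calT_1\cup\calT_2$. They split in $K$, and $q$ is a square modulo each. The product formula in $K$ gives
$$\leg{\xi_0}\fq=\gamma(q_1)\prod_{p\in\calT_1\cup\calT_2}\gamma(p)\prod_{v\in\Sigma_0}\prod_{w\mid v}(\xi_0,\varpi)_w.$$
For $v\in\Sigma_0$, the quadratic character $x\mapsto\prod_{w\mid v}(x,\varpi)_w$ is trivial on $\Q_v^*$, because $\Nm\varpi=q$ is a square in $\Q_v$. It is therefore trivial on the elements $x/\bar x=x^2/\Nm x$ of norm one. Its value at $\xi_0$ thus depends only on the square class of $P(t)$ in $\Q_v$, which is that of $P(t_v)$. So all factors other than $\gamma(p_1)\gamma(p_2)$ were fixed in advance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]
Suppose that the Brauer--Manin set is not empty. Section \ref{descent} gives a rational point except in case (2). In that case, we apply Proposition \ref{schinzel}.c) with the sign $\epsilon$ of Lemma \ref{pair2}, so that $\langle\bfd,\bfq\rangle=1$. By Lemmas \ref{pair1} and \ref{pair2}, the kernel of the Cassels--Tate pairing on $\langle\calG_0,\bfm,\bfq\rangle$ is exactly $\calG_0$. Theorem \ref{converse} gives a rational point on $C_t\subset S$.

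Finally, on a del Pezzo surface of degree four with a rational point, the rational points are dense in the Brauer--Manin set. This is the theorem of Salberger and Skorobogatov \cite{SS}.
\end{proof}

\section{Proof of the main theorem}\label{final}

Part a) of Theorem \ref{main} follows from Theorem \ref{hasse}.

For b), note that only $O(N^{3/2})$ pairs are not covered by Proposition \ref{generic}. Indeed, for fixed $n$, the values of $G$ are distinct and lie in an interval of length $8N$. Such an interval contains $O(N^{1/2})$ numbers of the form $y^2$ or $Dy^2$. For fixed $A\neq0$, there are $O(N^{1/2})$ values of $B$ with $AB$ a square. Hence $R_D(N)$ is the sum of \eqref{indicator} over the smooth pairs, up to $O(N^{3/2})$. Proposition \ref{count} completes the proof of b).

For c), we need the local densities $\mu_{p,j}=\int_{\Z_p^2}\sigma_p^j$.

\begin{lem}\label{signs}
There is an absolute $c>0$ such that $\mu_{p,2}\geq c$ for all $p$. If $D\neq-1$, then $|\mu_{p,1}|\leq(1-c)\mu_{p,2}$ for some $p\mid D$.
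\end{lem}

\begin{proof}
For large $p$, the first inequality follows from Lemmas \ref{easy} and \ref{ramified}. So does the second, if $p\mid D$. For each of the remaining primes, $\sigma_p$ depends on $D$ only through its class in the finite group $\Q_p^*/\Q_p^{*2}$, and is locally constant. It therefore suffices to show that $\sigma_p$ always takes the value $1$, and that it takes the value $-1$ if $p\mid D$ is odd or if $p=2$ and $D=\pm2$.

We may suppose that $p$ does not split. Fix a unit $B$, and let $A=Dp^{2l}$ with $l$ large. The surface is smooth and contains $(-A:1:0:p^l:0)$. It is enough to evaluate $\alpha$ at points with $t_1=1$ and $x\neq0$, where $x$ is a norm. If $\nu_p(x)\leq2$, the value is $(x+A,D)_p=1$. If $\nu_p(x)\geq3$, it is $(x+B,D)_p=(B,D)_p$. Hence $B=1$ gives $\sigma_p=1$.

For odd $p\mid D$, choose $B$ such that $B$ and $1-B$ are both non-residues. There are $\frac14(p-\leg{-1}p)\geq1$ such classes. By \eqref{diff}, $x$ is congruent to $0$ or $1-B$. It is a square modulo $p$, so $p\mid x$, and $\sigma_p=\leg Bp=-1$.

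For $D=\pm2$, take $B=13$, so that $(B,D)_2=-1$. We have to show that $\nu_2(x)\geq3$ at every point. Modulo a high power of $2$, equation \eqref{diff} reads
$$x(x+12)\equiv\pm2(t_3^2-t_4^2).$$
So $x$ is even. A difference of two squares never has valuation $1$, whence $4\mid x$. Suppose that $x=4x'$ with $x'$ odd. Then $(t_2,t_3,t_4)=2(a,b,d)$ with $a$ odd, and
$$x'=a^2\mp2b^2,\qquad b^2-d^2\equiv\pm2x'(x'+3).$$
If $b$ is odd, then $x'\equiv3\pmod4$, and a difference of two odd squares would have valuation $2$. If $b$ is even, then $x'\equiv1\pmod8$, and a difference of two even squares would have valuation $3$. Both are impossible.
\end{proof}

Put $a_0=3/4$, $a_1=1/4$ and $Y_{j,e}(s)=(s-1)^{a_e}Z_{j,e}(s)$. By the third and fourth steps of the proof of Proposition \ref{count},
$$Y_{j,e}(s)=h_{j,e}(s)\,L(s,\chi)^{1-a_e}\prod_{p\mid2D}y_{p,j,e}(s),\qquad y_{p,j,e}(s)=(1-p^{-s})^{a_e}Z_{p,j,e}(s).$$
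Here $h_{j,e}$ is holomorphic and bounded on $|s-1|\leq1/10$, independently of $D$. By Lemma \ref{signs}, $h_{2,0}(1)\gg1$.

For fixed $D$, we expand $Y_{j,e}$ at $s=1$ and apply Hankel's formula to b), as in the Selberg--Delange method \cite[\S II.5]{Te}. A term $(s-1)^{k-a_e}$ contributes $N^2(\log N)^{a_e-k-1}/\Gamma(a_e-k)$. This gives the expansion in c), with
\begin{equation}\label{defC}
C_0(D)=\frac{\mu_\infty}{2\Gamma(3/4)}\Biggl(\prod_p\frac{\mu_{p,2}}{(1-1/p)^{1/4}}-\prod_p\frac{\mu_{p,1}}{(1-1/p)^{1/4}}\Biggr).
\end{equation}
Here $\mu_\infty=4$ for $D>0$ and $\mu_\infty=3$ for $D<0$. The products are taken in increasing order of $p$, and converge by comparison with $L(1,\chi)^{1/4}$. Since $|\mu_{p,1}|\leq\mu_{p,2}$ for every $p$, Lemma \ref{signs} shows that $C_0(D)\asymp Y_{2,0}(1)>0$.

It remains to prove the uniform statement. By Theorem \ref{zerofree} and Littlewood's argument, there is an absolute $C$ such that $\log L(s,\chi)$ differs from $\sum_{p\leq(\log N)^C}\chi(p)p^{-s}$ by a bounded holomorphic function on $|s-1|\leq1/20$. Hence $L(1,\chi)^{\pm1}\ll\log\log N$, and $C_0(D)\gg_\eta N^{-\eta}$ for every $\eta>0$. Also, for a small absolute $c'>0$, we have $(L'/L)(s,\chi)\ll(\log N)^{1/4}$ on $|s-1|\leq2c'$. For $p\mid2D$, we have
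$$y_{p,2,0}(1)\gg1,\qquad|y_{p,j,e}(1)|\leq\frac{y_{p,2,0}(1)}{(1-1/p)^{e/2}},\qquad y_{p,j,e}'(s)\ll\frac{\log p}{p^{9/10}}.$$
As $\sum_{p\mid2D}p^{-9/10}\log p\ll(\log N)^{1/4}$, it follows that
$$Y_{j,e}(s)\ll C_0(D)(\log\log N)^e\exp\bigl(O(|s-1|(\log N)^{1/4})\bigr)\qquad(|s-1|\leq2c').$$
By Cauchy's estimate, $Y_{j,0}'$ satisfies the same bound on $|s-1|\leq c'$, with an extra factor $(\log N)^{1/4}$.

We insert these bounds into b). Relative to $C_0(D)N^2(\log N)^{-1/4}$, replacing $Y_{j,0}(s)$ by $Y_{j,0}(1)$ costs $O((\log N)^{-3/4})$. The terms with $e=1$ contribute $O((\log N)^{-1/2}\log\log N)$. The part of $\calH$ with $|s-1|>c'$ saves a power of $N$. So does the error term in b), when $|D|\leq N^{1-\eps}$. This proves Theorem \ref{main}.\qed

\begin{thebibliography}{CSS}

\bibitem[AW]{AW} N.~Achenjang and K.~Woo, {\em Prime values of linear forms and a quadratic form: one proof and two arithmetic applications}, arXiv:2611.16062.

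\bibitem[BB]{BB} R.~de la Bret\`eche and T.~D.~Browning, {\em Density of Ch\^atelet surfaces failing the Hasse principle}, Proc. London Math. Soc. 108 (2014).

\bibitem[Ca]{Ca} J.~W.~S.~Cassels, {\em Second descents for elliptic curves}, J. reine angew. Math. 494 (1998).

\bibitem[CT]{CT} J.-L.~Colliot-Th\'el\`ene, {\em Surfaces rationnelles fibr\'ees en coniques de degr\'e 4}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.

\bibitem[CS]{CS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, {\em Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem[CSS]{CSS} J.-L.~Colliot-Th\'el\`ene, A.~N.~Skorobogatov and P.~Swinnerton-Dyer, {\em Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points}, Invent. Math. 134 (1998).

\bibitem[FSS]{FSS} T.~Fisher, E.~F.~Schaefer and M.~Stoll, {\em The yoga of the Cassels--Tate pairing}, LMS J. Comput. Math. 13 (2010).

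\bibitem[FH]{FH} N.~Frantzikinakis and B.~Host, {\em Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. 30 (2017).

\bibitem[GS]{GS} B.~Green and M.~Sawhney, {\em Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem[Ha]{Ha} Y.~Harpaz, {\em Second descent and rational points on Kummer varieties}, Proc. London Math. Soc. 118 (2019).

\bibitem[JS]{JS} J.~Jahnel and D.~Schindler, {\em On the number of certain Del Pezzo surfaces of degree four violating the Hasse principle}, arXiv:1507.03869.

\bibitem[Ka1]{Ka} W.~Kai, {\em Linear patterns of prime elements in number fields}, arXiv:2306.16983, version of 2026.

\bibitem[Ka2]{Ka2} W.~Kai, {\em Notes on Mitsui's Prime Number Theorem with Siegel zeros}, arXiv:2209.11816.

\bibitem[Le]{Le} J.~Leng, {\em Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem[LS]{LS} J.~Lyczak and R.~Sarapin, {\em Quartic del Pezzo surfaces with a Brauer group of order 4}, arXiv:2110.13687.

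\bibitem[MS]{MS} V.~Mitankin and C.~Salgado, {\em Rational points on del Pezzo surfaces of degree four}, arXiv:2002.11539.

\bibitem[OA1]{OA1} OpenAI, {\em A pointwise 2-converse for elliptic curves with rational two-torsion}, preprint, 2026, github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, {\em The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, 2026, github.com/openai/math.

\bibitem[PP]{PP} S.~Peluse and S.~Prendiville, {\em Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem[SS]{SS} P.~Salberger and A.~N.~Skorobogatov, {\em Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991).

\bibitem[Sk]{Sk} A.~N.~Skorobogatov, {\em Torsors and rational points}, Cambridge University Press, 2001.

\bibitem[Te]{Te} G.~Tenenbaum, {\em Introduction to analytic and probabilistic number theory}, Cambridge University Press, 1995.

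\bibitem[VV]{VV} A.~V\'arilly-Alvarado and B.~Viray, {\em Arithmetic of del Pezzo surfaces of degree 4 and vertical Brauer groups}, Adv. Math. 255 (2014).

\end{thebibliography}

\end{document}
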